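\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,thm-restate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cost}{\operatorname{cost}}
\title{Polynomial Kernels for Hitting Non-null Cycles\\ and for Vertex Multiway Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a group labeled graph every arc carries an element of a group, and a cycle is non-null if the product of the labels along it is not the identity. {\sc Group Feedback Vertex Set} asks whether $k$ vertices meet all non-null cycles. It generalizes {\sc Odd Cycle Transversal} and {\sc Vertex Multiway Cut}.

We prove that, over any group, an instance can be reduced in deterministic polynomial time to an equivalent one with $k^{O(1)}$ vertices and arcs. The exponent does not depend on the group. We also prove that {\sc Vertex Multiway Cut} with any number of terminals has a deterministic polynomial kernel, where the best previous bound was quasi-polynomial. Both results follow from a covering theorem: in a graph with $k$ terminals, one can find $k^{O(1)}$ vertices that contain a minimum vertex multiway cut for every partition of the terminals.
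\end{abstract}

\section{Introduction}

A \emph{kernel} for a problem with parameter $k$ is a polynomial-time algorithm that replaces each instance by an equivalent one of size bounded in terms of $k$. Whether {\sc Multiway Cut} has a kernel of polynomial size is a long-standing question of the area (see~\cite{KW20,W22}). Here we are given a graph and a set of terminals, and must separate the terminals from each other by deleting at most $k$ other vertices.

The question is closely tied to non-null cycles. A \emph{group feedback vertex set} (gfvs) is a vertex set meeting all of them. In a part of the graph that has no non-null cycle, a gfvs acts as a multiway cut for an unknown partition of the boundary. Lokshtanov, Ramanujan and Saurabh~\cite{LRS} used this to prove the half-integral Erd\H{o}s-P\'osa property for non-null cycles. Their main tool finds, in any well-linked set of size $t^{O(t)}$, a vertex that lies in no minimal multiway cut of size at most $t$ on $t$ terminals. For a polynomial kernel one wants an irrelevant vertex as soon as the graph has polynomially many vertices, with no assumption on its connectivity.

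Kratsch and Wahlstr\"om~\cite{KW20} achieved this, by a randomized algorithm, for partitions into a fixed number of parts. This gives polynomial kernels for a fixed number of terminals and for a fixed finite group, with exponents that grow with these quantities. Wahlstr\"om~\cite{W22} removed the restriction for edge cuts, at the price of quasi-polynomial size. Eiben, Sharma and Wahlstr\"om~\cite{ESW} recently obtained quasi-polynomial bounds for vertex cuts. We prove polynomial bounds.

\begin{restatable}{theorem}{covering}\label{thm:cover}
There is a deterministic polynomial-time algorithm that, given a graph $G$ and a set $T$ of $k\ge2$ vertices, computes a set $Z\supseteq T$ of $k^{O(1)}$ vertices with the following property. For every $X\subseteq V(G)$ there is a set $X'$ with $X\cap T\subseteq X'\subseteq Z$ and $|X'|\le|X|$, such that any two vertices of $T$ that are connected in $G-X'$ are connected in $G-X$.
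\end{restatable}

In particular, $Z$ contains a minimum vertex multiway cut (with deletable terminals) for every partition of $T$, and a minimum vertex multicut for every set of pairs from $T$.

\begin{restatable}{theorem}{gfvs}\label{thm:gfvs}
There is a deterministic polynomial-time algorithm that, given a group $\Gamma$, a $\Gamma$-labeled graph and an integer $k\ge2$, computes an equivalent instance of {\sc Group Feedback Vertex Set} over $\Gamma$ with parameter at most $k$ and with $k^{O(1)}$ vertices and arcs. The exponent is independent of $\Gamma$.
\end{restatable}

\begin{restatable}{theorem}{mwc}\label{thm:mwc}
{\sc Vertex Multiway Cut}, parameterized by the solution size alone, has a deterministic polynomial kernel.
\end{restatable}

\begin{table}[t]
\centering\footnotesize
\begin{tabular}{lll}
\toprule
Problem & Kernel & Reference\\
\midrule
{\sc Odd Cycle Transversal} & polynomial & \cite{KW14} (randomized), \cite{KK}\\
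{\sc Vertex Multiway Cut}, $s$ terminals & $O(k^{s+1})$ vertices & \cite{KW20} (randomized)\\
{\sc Group Feedback Vertex Set}, fixed finite group & polynomial & \cite{KW20} (randomized)\\
{\sc Vertex Multiway Cut}, planar graphs & polynomial & \cite{JPL}\\
{\sc Edge Multiway Cut}, {\sc Group Feedback Edge Set} & $k^{O(\log^3k)}$ & \cite{W22} (randomized)\\
{\sc Vertex Multiway Cut} & quasi-polynomial & \cite{ESW}\\
\bottomrule
\end{tabular}
\caption{Earlier kernels for multiway cuts and non-null cycles.}
\end{table}

\paragraph{Our techniques.} We view a multiway cut as a coloring of a hypergraph and, as in~\cite{KW20}, look for one irrelevant hyperedge at a time. As in~\cite{W22}, we repeatedly pass to a region with a smaller boundary. To end with a polynomial bound, halving the boundary may cost only a constant factor in the number of candidates. There are two obstacles. The first is a \emph{hub}, a hyperedge on the boundary of many regions, which keeps all their boundaries large. The second is a long strip, which a cut can cross anywhere at the same cost.

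Our main tool is a cost reduction lemma. It finds a large region in which every optimal coloring with a dominant color cuts few hyperedges. Its proof combines the minimax theorem with the test function from the classical proof of Hardy's inequality. Together with ball growing in the style of~\cite{LR}, it turns ``almost monochromatic'' into ``exactly monochromatic''. We deduce that the colorings which matter for a typical region cut nearly all of its hubs, so hubs can be discounted. For strips, we show that one color class can be tracked through all scales, and that the price of extending it over the current candidates decreases geometrically. We use no representative sets and no matroid representations.

\paragraph{Related work on cut and feedback problems.} The parameterized study of {\sc Group Feedback Vertex Set} began with Guillemot~\cite{Gui}. Algorithms for the parameter $k$ alone are due to Cygan, Pilipczuk and Pilipczuk~\cite{CPP} and Wahlstr\"om~\cite{W14}. Our derivation of Theorem~\ref{thm:gfvs} from Theorem~\ref{thm:cover} follows the reductions to multiway cuts in~\cite{Gui,CPP,KW20,W22}. Some neighboring problems have no polynomial kernel unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. These include {\sc Multicut} and {\sc Directed Multiway Cut}~\cite{CKPPW}, and {\sc Directed Feedback Vertex Set}~\cite{DFVS}.

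\section{Preliminaries}

Logarithms are to base 2. ``One can compute'' always refers to deterministic polynomial time.

\paragraph{{\sf Group labeled graphs}.} A $\Gamma$-labeled graph is a digraph $G$ with a map $\Lambda$ from its arcs to $\Gamma$. Paths and cycles ignore directions, and an arc traversed backwards contributes the inverse of its label. We allow parallel arcs; subdividing them does not change the size of a minimum gfvs. The group is accessed through products, inverses and equality tests.

A map $\lambda:V(G)\to\Gamma$ is a \emph{consistent labeling} if $\lambda(v)=\lambda(u)\Lambda(e)$ for every arc $e=(u,v)$. It exists if and only if there is no non-null cycle. Given a gfvs $X$, one can \emph{untangle} the labels so that all arcs of $G-X$ carry the identity and the non-null cycles stay the same (see~\cite{CPP,LRS}).

\begin{proposition}[\cite{CGGGLS,CCG}]\label{prop:gallai}
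Given a group labeled graph, a vertex set $A$ and an integer $k$, one can compute either $k+1$ vertex-disjoint non-null paths with both ends in $A$, or at most $2k$ vertices meeting all such paths.
\end{proposition}

\begin{proposition}[\cite{LW,GVY}]\label{prop:apx}
{\sc Group Feedback Vertex Set} has a polynomial-time $O(\log\mathrm{OPT})$-approximation, and {\sc Vertex Multiway Cut} has a polynomial-time $2$-approximation.
\end{proposition}

\paragraph{{\sf Hypergraphs}.} We fix a hypergraph with node set $V$. For $W\subseteq V$, let $E(W)$ be the set of hyperedges contained in $W$, and $\delta(W)$ the set of those meeting both $W$ and $V\setminus W$. For $U\subseteq W$, put $\delta_W(U)=\delta(U)\cap E(W)$ and $d_W(U)=|\delta_W(U)|$. Thus $\delta(U)\subseteq\delta_W(U)\cup\delta(W)$. The function $d_W$ is symmetric and submodular, so
\begin{equation}\label{eq:posi}
d_W(U\setminus U')+d_W(U'\setminus U)\le d_W(U)+d_W(U').
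\end{equation}
Every set function that we minimize is submodular, so a minimizer can be computed~\cite{GLS}.

\paragraph{{\sf Colorings}.} We also fix $S\subseteq V$ and an integer $k\ge2$ with $|\delta(S)|\le k$. A coloring of $V$ \emph{cuts} the hyperedges that are not monochromatic. It is \emph{optimal} if no coloring that agrees with it outside $S$ cuts fewer hyperedges. For a coloring clear from the context, $\cost(W)$ is the number of cut hyperedges in $E(W)$. A coloring \emph{splits} a set $J$ if it is optimal and not constant on $J$.

\begin{observation}\label{obs:exchange}
For an optimal coloring, a color $\alpha$ and a set $W\subseteq S$, $\cost(W)$ is at most the number of uncut hyperedges in $\delta(W)$ whose color is not $\alpha$. In particular, $\cost(S)\le k$.
\end{observation}

Indeed, these are the only hyperedges that become cut when all of $W$ is recolored with $\alpha$. This is the expansion move of~\cite{BVZ}.

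A hyperedge of $E(S)$ is \emph{irrelevant} if every coloring of $V\setminus S$ has an optimal extension that does not cut it. A set $J\subseteq S$ is \emph{mergeable} if every coloring of $V\setminus S$ has an optimal extension that is constant on $J$. We add to each $h\in E(S)$ a new \emph{private node} $v_h\in S$ that lies in no other hyperedge. This does not change which hyperedges are irrelevant.

\begin{lemma}\label{lem:merge}
Given a mergeable set $J$ of more than $k$ private nodes, one can compute an irrelevant hyperedge.
\end{lemma}
\begin{proof}
Choose $N$ with $J\subseteq N\subseteq S$ and $|\delta(N)|$ minimum. As $|\delta(N)|\le k$, some $h$ with $v_h\in J$ lies in $E(N)$. Consider an optimal coloring with a color class $A\supseteq J$. We have $|\delta(A\cap N)|\ge|\delta(N)|$, and so $|\delta(A\cup N)|\le|\delta(A)|$. Hence the coloring stays optimal when $N$ is added to the class $A$, and then $h$ is uncut.
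\end{proof}

\begin{lemma}\label{lem:cap}
Let $W_1,\dots,W_M\subseteq S$ be disjoint sets, each containing a private node, and let $H\supseteq\bigcup_i\delta(W_i)$. If $M>(k+2)|H|^2$, one can compute an irrelevant hyperedge.
\end{lemma}
\begin{proof}
All but $|H|$ of the sets contain a node $v_h$ with $h\notin H$, and so contain $h$. Keep only these sets, and replace each by the component of $(W_i,E(W_i))$ containing $h$. Its boundary is still in $H$. For each pair of hyperedges of $H$, mark $k+1$ components that both meet, or all of them if there are fewer. Some component $W$ is unmarked.

Consider an optimal coloring and two uncut hyperedges of $\delta(W)$. They meet $k+1$ common components. One of these has cost zero and is therefore monochromatic, so the two hyperedges have the same color. Observation~\ref{obs:exchange} now gives $\cost(W)=0$. So every hyperedge of $E(W)$ is irrelevant.
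\end{proof}

\paragraph{{\sf Width}.} The next notion measures a boundary while discounting hyperedges that are nearly always cut. A list of hyperedges has \emph{width} $w$ with respect to $J$ if, for every real $\Delta\ge1$ and every coloring that splits $J$, at most $w/\Delta$ hyperedges in positions greater than $\Delta w$ are uncut. The property is preserved when we increase $w$, take a sublist, or shrink $J$.

\begin{observation}\label{obs:width}
Consider only colorings that split $J$.
\begin{enumerate}\setlength\itemsep{0pt}
\item A list of width $w$ has at most $2w$ uncut hyperedges, and none if $w<1$.
\item A list of at most $x$ hyperedges, of which each coloring leaves at most $y$ uncut, has width $\sqrt{xy}$.
\item Lists of widths $w_1,\dots,w_r$ can be merged into a list of width $\sum_iw_i$.
\end{enumerate}
\end{observation}
\begin{proof}
For the first part take $\Delta=1$. For the second, every $\Delta$ satisfies $\sqrt{xy}/\Delta\ge y$ or $\Delta\sqrt{xy}\ge x$. For the third, give the $j$th entry of the $i$th list the key $j/w_i$, sort by keys, and remove repetitions.
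\end{proof}

\paragraph{{\sf Cells}.} We fix the constants
\[
a=1/500,\qquad b=2003,\qquad c=10^8,\qquad\gamma=a/(2c).
\]
Let $M_0$ be a sufficiently large power of two for which $M_0^{\gamma/2}$ is an integer, and let $B=2M_0^a$. An \emph{order} is a number $M_0^j$ with $j$ a positive integer.

\begin{definition}
A {\bf cell} is a triple $(Z,J,K)$, where $Z\subseteq S$, $J\subseteq Z$ is a non-empty set of private nodes, and $K>0$, such that $\cost(Z)\le K$ for every coloring that splits $J$. It comes with a listing of $\delta(Z)$ of width $BK$ with respect to $J$. We call $K$ its {\bf scale}.
\end{definition}

\begin{definition}
A set $J\subseteq W$ is {\bf $y$-solid in $W$} if $d_W(U)+\cost(U)>y$ for every coloring that splits $J$ and every $U\subseteq W$ that contains at least half of $J$.
\end{definition}

In particular, a coloring that splits such a set has $\cost(W)>y$. If $J\subseteq W'\subseteq W$, then $J$ is $(y-d_W(W'))$-solid in $W'$.

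\paragraph{{\sf Remark}.} The constants are chosen for ease of checking. We use without comment inequalities that hold once $M_0$ is large enough.

\section{Cost reduction lemma}

Throughout this section $(Z,J,K)$ is a cell and $n=|J|$. We first prove the cost reduction lemma, and then use it to divide the cell into pieces that contain solid sets.

\begin{lemma}\label{lem:cost}
Given a probability distribution $\mu$ on $Z$ and an integer $\Delta\ge1$, one can compute $W\subseteq Z$ with $d_Z(W)\le8\Delta^3BK$ and $\mu(W)\ge1-1/\Delta$ that has the following property. Every coloring that splits $J$ and has a color class of measure at least $1-\Delta^{-5}$ satisfies $\cost(W)\le16BK/\Delta$.
\end{lemma}
\begin{proof}
Let $w=BK$, and let $D$ consist of the hyperedges of $\delta(Z)$ in positions at most $\Delta w$. For $f:Z\to[0,1]$, write $f^-_h$ and $f^+_h$ for the minimum and maximum of $f$ on $h\cap Z$, and $\mu(f)$ for its mean. For $u,\psi:Z\to[0,1]$ define
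\begin{align*}
F(u,\psi)&=\sum_{h\in E(Z)}u^-_h(\psi^+_h-\psi^-_h)+\sum_{h\in D}u^-_h\psi^+_h,\\
L(u,\psi)&=\sum_{h\in E(Z)}(u^+_h-u^-_h)\psi^-_h,\qquad\qquad \|\psi\|=\sum_{h\in E(Z)}(\psi^+_h-\psi^-_h).
\end{align*}
The function $F$ is concave in $u$ and convex in $\psi$, while $L$ is convex in $u$ and concave in $\psi$. Let $\mathcal U$ be the set of all $u$ such that $\mu(u)\le\Delta^{-5}$ and $L(u,\psi)\le F(u,\psi)+w/\Delta$ for all $\psi$. It is compact and convex, and contains $0$.

Take a coloring as in the statement, with dominant color $\alpha$. Let $u$ be the indicator of the nodes of $Z$ not colored $\alpha$. Apply Observation~\ref{obs:exchange} to $\{\psi>\tau\}$ and integrate over $\tau\in[0,1]$. At most $w/\Delta$ hyperedges of $\delta(Z)\setminus D$ are uncut, so
\begin{equation}\label{eq:coarea}
\sum_{h\in E(Z)\text{ cut}}\psi^-_h\le F(u,\psi)+w/\Delta .
\end{equation}
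The left side is at least $L(u,\psi)$. Hence $u\in\mathcal U$.

Now let $u\in\mathcal U$ be arbitrary, and put $\psi=(1+\Delta^4u)^{-1/2}$. From $\sqrt{1+x}\le1+x/2$ we get
\[
(\Delta^{-4}+u^-_h)(\psi^+_h-\psi^-_h)\le\tfrac12(u^+_h-u^-_h)\psi^-_h .
\]
Also $u^-_h\psi^+_h\le\Delta^{-2}$. Summing over the hyperedges gives
\[
\Delta^{-4}\|\psi\|+F(u,\psi)\le\tfrac12L(u,\psi)+\frac w\Delta\le\tfrac12F(u,\psi)+\frac{3w}{2\Delta}.
\]
So $F(u,\psi)\le3w/\Delta$. Since $1-\psi\le\Delta^4u/2$, the function $\psi$ lies in the compact convex set
\[
\Psi=\{\psi:\ \|\psi\|\le2\Delta^3w,\ \ \mu(1-\psi)\le1/(2\Delta)\}.
\]
By the minimax theorem, a single $\psi\in\Psi$ satisfies $F(u,\psi)\le3w/\Delta$ for all $u\in\mathcal U$.

Such a $\psi$ can be computed. By integration over level sets, the constraints defining $\mathcal U$ are needed only for $0/1$-valued test functions, so $\mathcal U$ is a polytope whose inequalities have polynomial encoding length. Finding a violated constraint is a linear program. So the ellipsoid method~\cite{GLS} maximizes $F(\cdot,\psi)$ over $\mathcal U$ for any given $\psi$. This is a separation oracle for the polytope of suitable functions $\psi$, and a second application of the ellipsoid method finds one.

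Finally, choose $\tau\in[1/4,1/2]$ such that $W=\{\psi>\tau\}$ has $d_Z(W)\le4\|\psi\|$. Then $\mu(Z\setminus W)\le2\mu(1-\psi)\le1/\Delta$, and (\ref{eq:coarea}) gives $\cost(W)/4\le4w/\Delta$.
\end{proof}

Each of the next three lemmas may stop early with the following structure, which will let us decrease the scale.

\begin{definition}
A {\bf shattering} of order $M$ consists of disjoint sets $W_1,\dots,W_M\subseteq Z$ and a set $H$ of at most $KM^a$ hyperedges, such that $|W_i\cap J|\ge n/M^c$ and $|\delta_Z(W_i)\setminus H|\le KM^{-\gamma}$ for all $i$.
\end{definition}

\begin{lemma}\label{lem:peel}
Let $\Delta$ be an order, $W\subseteq Z$ with $d_Z(W)\le K\Delta$, $Q\subseteq J\cap W$, $0<y\le K$ and $p>0$. One can compute either a shattering of order at least $\Delta$, or disjoint sets $U_1,\dots,U_r\subseteq W$ with $r\le2\Delta^{2000}$ such that
\begin{enumerate}\setlength\itemsep{0pt}
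\item $d_W(U_i)\le6y$ and $|U_i\cap Q|\le3p/2$ for all $i$, and
\item every $U\subseteq W$ with $d_W(U)\le y$ and $|U\cap Q|\le p$ contains at most $n/\Delta$ nodes of $Q\setminus\bigcup_iU_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma=\Delta^{-2000}$. We find the sets one at a time, ignoring disjointness for now. Let $Q'$ be the part of $Q$ not yet covered.

Consider the following game. The minimizer picks a matrix $\pi$ on $Q'\times Q'$ with entries in $[0,1/(\sigma n)]$ and row sums at most $1$. The maximizer picks non-negative lengths on $E(W)$ of total at most $y$. Let $\operatorname{dist}$ be the resulting shortest-path distance on $W$, truncated at $1$. The payoff is
\[
\sum_{v\in Q'}\Bigl(1-\sum_{v'\in Q'}\pi(v,v')\bigl(1-\operatorname{dist}(v,v')\bigr)\Bigr).
\]
With variables for the distances this is a bilinear game on two explicit polytopes. So its value and optimal strategies are found by linear programming.

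\emph{Case 1: the value is at most $n/(16\Delta)$.} Let $\pi$ be optimal, and write $\pi(v,U)=\sum_{v'\in U\cap Q'}\pi(v,v')$. For each $v\in Q'$, minimize
\[
d_W(U)/y+16\bigl(1-\pi(v,U)\bigr)+4|U\cap Q|/p
\]
over $U\subseteq W$. A set of value at most $6$ satisfies the first condition of the lemma. It also has $\pi(v,U)\ge1/2$, so it contains at least $\sigma n/2$ nodes of $Q'$. If we find such a set, we add it to our family and repeat. This happens at most $2/\sigma$ times, and at most $n$ times.

If there is no such set, the second condition holds. To see this, suppose that $U$ violates it, and give length $1$ to $\delta_W(U)$ and $0$ to the other hyperedges. Then $\sum_{v\in U\cap Q'}(1-\pi(v,U))\le n/(16\Delta)$. So some $v$ has $1-\pi(v,U)\le1/16$, and $U$ has value at most $6$ for this $v$, a contradiction.

It remains to make the sets disjoint. By (\ref{eq:posi}), one of any two overlapping sets can give up their intersection without increasing $d_W$. This does not change the union.

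\emph{Case 2: the value exceeds $n/(16\Delta)$.} Take optimal lengths. Put $r_i=6^{-i}/(32\Delta)$ and $\sigma_i=\sigma^{2^i}$ for $i\ge0$. Let $n_i(v)$ be the number of nodes of $Q'$ within distance $r_i$ of $v$. If $n_0(v)\ge\sigma n$, the minimizer can make the term of $v$ at most $r_0$. Every term is at most $1$, and the value exceeds $2r_0n$. So more than $r_0n$ nodes $v\in Q'$ have $n_0(v)<\sigma_0n$.

Each such $v$ has an index $i$ with $n_i(v)<\sigma_in$ and $n_{i+1}(v)\ge\sigma_{i+1}n$. Some index $i$ serves at least $2^{-i-1}r_0n$ nodes. Among them we greedily choose $M=\sigma_i^{-1/2}\le2^{-i-1}r_0/\sigma_i$ centers at pairwise distances greater than $r_i$.

Take the balls in $W$ around the centers, with a common radius chosen uniformly from $[r_{i+1},2r_{i+1}]$. They are disjoint, and each contains at least $\sigma_{i+1}n=n/M^4$ nodes of $J$. A hyperedge of length $\ell<2r_{i+1}$ cannot meet two balls. So it is on the boundary of a ball only if it is on the boundary of their union, which has probability at most $\ell/r_{i+1}$. For longer hyperedges this bound is trivial. Hence for some radius at most $y/r_{i+1}$ hyperedges of $E(W)$ are on the boundary of a ball. Let $H$ consist of these and of $\delta_Z(W)$. Then $|H|\le193\cdot6^i\Delta K\le K\Delta^{2^{i+1}}=KM^a$, and we have a shattering.
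\end{proof}

Alternating Lemmas~\ref{lem:cost} and~\ref{lem:peel} removes minority colors completely.

\begin{lemma}\label{lem:exact}
Let $\Delta$ be an order and $Q\subseteq J$ with $|Q|\ge n/\Delta$. One can compute either a shattering of order at least $\Delta$, or a set $Q'\subseteq Q$ with $|Q'|\ge|Q|/2$ that has the following property. Every optimal coloring that gives one color to all but $n\Delta^{-b}$ nodes of $Q$ is constant on $Q'$.
\end{lemma}
\begin{proof}
We need only consider such colorings that split $J$. Let $\Delta_j=\Delta^{2^j}$. We construct $Q=Q_0\supseteq Q_1\supseteq\cdots$ with $|Q_j\setminus Q_{j+1}|\le2|Q|/\Delta_j$, such that in each of these colorings the dominant color misses at most $n\Delta_j^{-b}$ nodes of $Q_j$. Then $|Q_j|\ge|Q|/2$ for all $j$, and we return $Q_j$ once $n\Delta_j^{-b}<1$.

Given $Q_j$, apply Lemma~\ref{lem:cost} with $\Delta_j$ and the uniform distribution on $Q_j$. We obtain $W$ with $d_Z(W)\le K\Delta_j^4$ that misses at most $|Q|/\Delta_j$ nodes of $Q_j$. In each of our colorings, the set $U$ of nodes of $W$ outside the dominant class has $d_W(U)\le\cost(W)\le y$, where $y=16BK/\Delta_j$.

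Apply Lemma~\ref{lem:peel} to $W$, $Q_j\cap W$, $y$ and $p=n\Delta_j^{-b}$, with the order $\Delta_j^{2b}$. We may assume that it returns sets $U_1,\dots,U_r$. If they cover at most $n\Delta_j^{-2}\le|Q|/\Delta_j$ nodes of $Q_j$, then $Q_{j+1}=(Q_j\cap W)\setminus\bigcup_iU_i$ is as required.

Otherwise, consider the sets $U_i$ that contain at least $n\Delta_j^{-2}/(2r)$ nodes of $Q_j$. Together they cover at least $n\Delta_j^{-2}/2$ such nodes, so there are at least $\Delta_j^{b-2}/3$ of them. Take $M=\Delta_j^{2000}$ of them, and let $H=\delta_Z(W)$. This is a shattering, because $|H|\le KM^a$, $6y\le KM^{-\gamma}$ and $2r\Delta_j^2\le M^c$.
\end{proof}

\begin{lemma}\label{lem:core}
Let $M$ be an order, $W\subseteq Z$ with $d_Z(W)\le KM^a$ and $|W\cap J|\ge n/M$, and $0<y\le K$. One can compute one of the following:
\begin{enumerate}\setlength\itemsep{0pt}
\item a shattering of order at least $M$;
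\item $M$ disjoint sets $W'\subseteq W$, each with $|W'\cap J|\ge n/M^c$ and $d_W(W')\le36y\log M$;
\item a subset of $J\cap W$ of size at least $n/M^5$ that is $y$-solid in $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
We stop whenever a shattering is returned. We maintain a family of disjoint sets, initially $\{W\}$. Let $W'$ be a member with $n'=|W'\cap J|>n/(2M^2)$. Apply Lemma~\ref{lem:peel} to $W'$, $J\cap W'$, $y$ and $p=n'/2$, with the order $M^{4b}$. Let $Q$ be the part of $J\cap W'$ not covered by the resulting sets $U_1,\dots,U_r$.

If $|Q|<n'/M$, replace $W'$ by those $U_i$ that contain at least $n'/(Mr)$ nodes of $J$. This loses at most a fraction $2/M$ of $J\cap W'$. Each new set has at most $3n'/4$ nodes of $J$, and $d_W(U_i)\le d_W(W')+6y$. So the process has depth at most $6\log M$, and every set in it has $d_W\le36y\log M$. In particular Lemma~\ref{lem:peel} remains applicable. If the process runs to the end, the final sets cover at least $n/(2M)$ nodes of $J$. Each has between $n/M^c$ and $n/(2M^2)$ of them, which gives the second outcome.

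Suppose instead that at some point $|Q|\ge n'/M\ge n/M^4$. Put $t=nM^{-4b}$. If $U\subseteq W$ and $d_W(U)\le y$, then the second condition of Lemma~\ref{lem:peel} applies to $W'\cap U$ or to $W'\setminus U$. Hence
\begin{equation}\label{eq:gap}
|U\cap Q|\le t\quad\text{or}\quad|U\cap Q|\ge|Q|-t.
\end{equation}
Apply Lemma~\ref{lem:exact} to $Q$ with the order $M^4$. We claim that the resulting set $Q'$ is $y$-solid in $W$. Let $U\subseteq W$ contain half of $Q'$, and consider an optimal coloring with $d_W(U)+\cost(U)\le y$. The intersection of $U$ with any union of color classes has $d_W\le y$, and so satisfies (\ref{eq:gap}). Since $|U\cap Q|>t$ and $2t<|Q|-t$, adding the classes one at a time shows that a single class has more than $t$ nodes in $U\cap Q$. By (\ref{eq:gap}) it misses at most $t$ nodes of $Q$. So the coloring is constant on $Q'$.
\end{proof}

\begin{lemma}\label{lem:divide}
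One can compute either a mergeable subset of $J$ of size at least $n/M_0^5$, or an order $M$, a set $H$ of at most $KM^a$ hyperedges, disjoint {\bf pieces} $W_1,\dots,W_M\subseteq Z$ and sets $J_i\subseteq J\cap W_i$ such that
\begin{enumerate}\setlength\itemsep{0pt}
\item $|J_i|\ge n/M^{5c}$ and $J_i$ is $KM^{-a}$-solid in $W_i$, and
\item $|\delta_Z(W_i)\setminus H|$ is at most $36K\log M_0$ if $M=M_0$, and at most $KM^{-\gamma}$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:core} to $Z$ with the order $M_0$ and $y=K$. No coloring splits a subset of $J$ that is $K$-solid in $Z$, so the third outcome gives a mergeable set. In the other outcomes we have an order $M$, a set $H$ and pieces satisfying the second condition, each with at least $n/M^c$ nodes of $J$.

Apply Lemma~\ref{lem:core} to each piece $W_i$, with the order $M^c$ and $y=KM^{-a}=K(M^c)^{-2\gamma}$. If the third outcome occurs every time, we are done. The second outcome, together with $\delta_Z(W_i)$, is a shattering of order $M^c$. So otherwise we have a shattering of larger order, and we repeat this step with it. The process ends because no shattering has order greater than $n$.
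\end{proof}

\section{The main theorem}

All our results follow from the next theorem.

\begin{theorem}\label{thm:irrelevant}
There is a constant $C$ such that, if $|E(S)|\ge k^C$, one can compute an irrelevant hyperedge.
\end{theorem}

Subsection~\ref{sub:hubs} shows that hubs contribute little to the width of a typical piece. Subsection~\ref{sub:tree} uses this to build a deep tree of cells. Subsection~\ref{sub:descent} finds a mergeable set in the tree, and Subsection~\ref{sub:kernels} derives the theorems of the introduction.

\subsection{Hyperedges shared by many pieces}\label{sub:hubs}

\begin{lemma}\label{lem:hubs}
Let $(Z,J,K)$ be a cell, $\Delta\ge B$ an integer, and $H$ a set of at most $K\Delta$ hyperedges. Let $W_1,\dots,W_m\subseteq Z$ be disjoint, and let $J_i\subseteq J$ be non-empty and $K/\Delta$-solid in $W_i$. One can compute sets $Z_i$ with $J_i\subseteq Z_i\subseteq W_i$ and $d_{W_i}(Z_i)\le K/\Delta^2$, and at most $4m/\Delta+\Delta^{52}$ exceptional indices, such that the following holds. If $i$ is not exceptional, every coloring that splits $J_i$ cuts all but at most $K/\Delta^5$ of the hyperedges of $H$ that meet $Z_i$.
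\end{lemma}
\begin{proof}
Choose $Z_i$ between $J_i$ and $W_i$ to minimize
\[
d_{W_i}(Z_i)+\Delta^{-3}|\{h\in H:h\cap Z_i\ne\emptyset\}|.
\]
Comparison with $W_i$ gives $d_{W_i}(Z_i)\le K/\Delta^2$. For $h\in H$, let $I(h)$ be the set of indices $i$ such that $h$ meets $Z_i$. Call $h$ \emph{heavy} if $|I(h)|\ge\Delta^{45}$. For heavy $h$, let $\mu_h$ be the average over $i\in I(h)$ of the uniform distributions on $J_i$. Let $U_h$ be the set given by Lemma~\ref{lem:cost} for $\mu_h$ and $\Delta^7$. Then $d_Z(U_h)\le8\Delta^{22}K$ and $\mu_h(U_h)\ge1-\Delta^{-7}$.

For $i\in I(h)$, call the pair $(h,i)$ \emph{good} if $h$ is heavy, $U_h$ contains half of $J_i$, and $d_{W_i}(U_h\cap W_i)\le K/(2\Delta)$. Otherwise call it \emph{bad}. A heavy hyperedge is in at most $2\Delta^{-7}m+16\Delta^{23}$ bad pairs, and any other is in fewer than $\Delta^{45}$. Declare $i$ exceptional if it is in more than $K/(2\Delta^5)$ bad pairs. There are at most $2\Delta^6(2\Delta^{-7}m+\Delta^{45})$ such indices, as required.

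Fix a coloring that splits $J$. As $\cost(Z)\le K$, it splits at most $\Delta$ of the sets $J_j$. A \emph{mismatch} is a pair $(h,j)$ with $j\in I(h)$ such that $h$ and $J_j$ are monochromatic, in different colors. Suppose that $J_j$ is monochromatic, and intersect $Z_j$ with its color class. This increases $d_{W_j}$ by at most $\cost(W_j)$, and the new set avoids every $h$ in a mismatch with $j$. By the choice of $Z_j$, there are at most $\Delta^3\cost(W_j)$ such $h$. So there are at most $\Delta^3K$ mismatches in total, and at most $K/\Delta^6$ hyperedges are in more than $\Delta^9$ of them.

Now let $(h,i)$ be good, where $h$ is uncut and is in at most $\Delta^9$ mismatches. The color of $h$ has $\mu_h$-measure at least $1-(\Delta+\Delta^9)/\Delta^{45}\ge1-\Delta^{-35}$. Hence $\cost(U_h)\le16BK/\Delta^7\le K/(2\Delta)$. Solidity, applied to $U_h\cap W_i$, shows that the coloring does not split $J_i$. So if it does split $J_i$ and $i$ is not exceptional, at most $K/(2\Delta^5)+K/\Delta^6$ hyperedges of $H$ that meet $Z_i$ are uncut.
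\end{proof}

\subsection{A tree of cells}\label{sub:tree}

\begin{lemma}\label{lem:tree}
For every constant $C_1$ there is a constant $C$ such that the following holds if $|E(S)|\ge k^C$. One can compute either an irrelevant hyperedge, or a complete binary tree of cells, of height $\eta=\lceil C_1\log k\rceil$, with these properties.
\begin{enumerate}\setlength\itemsep{0pt}
\item Every cell $(Z,J,K)$ has $1\le K\le k$ and $|J|>k$.
\item Each child $(Z',J',K')$ of $(Z,J,K)$ has $Z'\subseteq Z$ and $J'\subseteq J$, and the sets $Z'$ of the two children are disjoint.
\item Either $K'\le K/2$, or $K'=K$ and $J'$ is $K/B$-solid in $Z'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $t^*=O(\log k)$ with $2^{t^*}>M_0^\eta k^{2/\gamma}$. We build generations $t=0,\dots,t^*$. Generation $t$ consists of $N_t$ disjoint cells of a common scale $K_t\ge1$. Generation $0$ is the cell $(S,J,k)$, where $J$ is the set of all private nodes. Step $t$ chooses an order $M_t$ and sets
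\[
N_{t+1}=N_t\sqrt{M_t},\qquad K_{t+1}=\begin{cases}K_t&\text{if }M_t=M_0,\\ K_tM_t^{-\gamma/2}&\text{otherwise.}\end{cases}
\]
While the scale is at least $1$, the orders that exceed $M_0$ therefore have product at most $k^{2/\gamma}$.

Each cell $Z$ of generation $t$ carries a set $F(Z)$ of at most $BK_t$ hyperedges, with $F(S)=\delta(S)$. When it is divided, it also receives a set $H(Z)\supseteq F(Z)$ of at most $K_tM_t^{2a}$ hyperedges. We maintain that $\delta(Z)$ is covered by $F(Z)$ and the sets $H(\cdot)$ of the proper ancestors of $Z$. In particular $|\delta(Z)|\le k^{O(1)}$.

\emph{Dividing.} Apply Lemma~\ref{lem:divide} to every cell of generation $t$, and stop if it returns a mergeable set. For some $j\ge1$, at least $2^{-j}N_t$ cells receive the order $M_t=M_0^j$. We keep the pieces of these cells; there are at least $4N_{t+1}$ of them. For each of these cells put $H(Z)=F(Z)\cup H$, with $H$ from Lemma~\ref{lem:divide}.

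If $M_t>M_0$ and $M_t^\gamma>k$, the boundaries of all pieces of $Z$ lie in $H\cup\delta(Z)$. This set has size at most $kM_t^a+k^{O(1)}$. So Lemma~\ref{lem:cap} gives an irrelevant hyperedge unless $M_t\le k^{O(1)}$, which we now assume.

\emph{Discounting hubs.} For $g\le t$ put $\Pi_g=M_gM_{g+1}\cdots M_t$ and $\Delta_g=\Pi_g^{2a}$. Since $K_g\le K_t\Pi_g^a$, we have
\begin{equation}\label{eq:sums}
K_g/\Delta_g\le K_tM_t^{-a}\qquad\text{and}\qquad\sum_{g\le t}K_g/\Delta_g^2\le2K_tM_t^{-3a}.
\end{equation}
For each $g\le t$ and each cell of generation $g$ that contains new pieces, apply Lemma~\ref{lem:hubs} to these pieces, with $\Delta_g$ and the set $H(\cdot)$ of that cell. The first inequality of (\ref{eq:sums}) gives the required solidity. We have $\sum_g4/\Delta_g\le1/2$ and
\[
\sum_{g\le t}N_g\Delta_g^{52}=N_{t+1}\sum_{g\le t}\Pi_g^{104a-1/2}\le N_{t+1}.
\]
So we can keep $N_{t+1}$ pieces that are never exceptional.

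Let $W_i\subseteq Z$ be one of them. Let $Z'$ be the intersection of the $t+1$ subsets of $W_i$ that Lemma~\ref{lem:hubs} returned, and put $F(Z')=(\delta_Z(W_i)\setminus H)\cup\delta_{W_i}(Z')$. By (\ref{eq:sums}), $d_{W_i}(Z')\le2K_tM_t^{-3a}$. Every hyperedge of $\delta(Z')\setminus F(Z')$ lies in the set $H(\cdot)$ of an ancestor. For the ancestor in generation $g$ there are at most $K_g\Delta_g$ such hyperedges, and a coloring that splits $J_i$ leaves at most $K_g/\Delta_g^5$ of them uncut. So they have width $K_g/\Delta_g^2$. By Observation~\ref{obs:width}, we can list $\delta(Z')$ with width $|F(Z')|+2K_tM_t^{-3a}$ with respect to $J_i$.

If $M_t=M_0$, this width is at most $BK_t$. The cost bound $K_t$ is inherited from the parent, and $J_i$ is $K_t/B$-solid in $Z'$. If $M_t>M_0$, the width is at most $2K_tM_t^{-\gamma}\le K_{t+1}/2$, and Observations~\ref{obs:exchange} and~\ref{obs:width} give the cost bound $K_{t+1}$. In both cases $(Z',J_i,K_{t+1})$ is a cell, and the third property holds. If $K_{t+1}<1$, every coloring that splits $J_i$ cuts all of $\delta(Z')$. It then stays optimal when $Z'$ is made monochromatic, so $J_i$ is mergeable and we stop.

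Step $t$ divides the size of the sets $J$ by at most $M_t^{5c}$, and the product of all the orders is $k^{O(1)}$. So for large $C$ all sets $J$, and any mergeable set at which we stop, have more than $k$ nodes. In the latter case Lemma~\ref{lem:merge} applies.

\emph{Extracting the tree.} Define the \emph{rank} of a cell as the largest height of a complete binary tree rooted at it, where the two children of a cell may be any two disjoint proper descendants. Rank does not increase from one generation to the next, and at most one child of a cell has the same rank as the cell. Suppose that the initial cell has rank less than $\eta$. A cell of generation $t^*$ is determined by the fewer than $\eta$ steps at which the rank drops on the way to it, together with the choices made at these steps. Hence $N_{t^*}\le2^{t^*}M_0^\eta k^{2/\gamma}<4^{t^*}$. This contradicts $N_{t+1}\ge4N_t$. So the tree exists, and it is found by dynamic programming. It inherits the three properties.
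\end{proof}

\subsection{Descending the tree}\label{sub:descent}

Fix a tree as in Lemma~\ref{lem:tree} and a constant $R$, to be chosen later. The \emph{top cell} $(Z^*,J^*,K^*)$ is a cell that minimizes $K\cdot2^{\mathrm{depth}/R}$. Its depth is at most $R\log k$, and
\begin{equation}\label{eq:slow}
\text{every cell $\ell$ levels below the top cell has scale at least }2^{-\ell/R}K^*.
\end{equation}
For an integer $q\ge0$, let $F_q$ be the set of hyperedges of $\delta(Z^*)$ in positions greater than $2^qBK^*$. For $Y\subseteq Z^*$ define
\[
r_q(Y)=\min_{Y\subseteq N\subseteq Z^*}|\delta(N)\setminus F_q|,\qquad\qquad\rho(Y)=\sum_{q\ge0}\frac{r_q(Y)}{4^qBK^*}.
\]
These functions are monotone and submodular, and $0\le\rho\le2$. We can evaluate $\rho$ exactly, since $F_q$ is empty for large $q$. Write $\rho(Y\mid A)=\rho(Y\cup A)-\rho(A)$. This does not increase when $Y$ shrinks or $A$ grows.

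\begin{definition}
An {\bf anchor system} for a cell $(Z,J,K)$ below the top cell is a family of sets $A\subseteq Z^*\setminus Z$, called anchors, with positive weights $\omega(A)$. For every coloring that splits $J$, the monochromatic anchors must have total weight at least $1$. The {\bf slack} of $A$ is $\rho(J\mid A)$, and the {\bf potential} of the system is $\sum_A\omega(A)\rho(J\mid A)$.
\end{definition}

Let $q_0=\log(16B^2)$ and $\varepsilon=8^{-q_0}$. For cells $(Z_i,J_i,K_i)$ and a set $P$ of indices, we write $J_P=\bigcup_{i\in P}J_i$.

\begin{lemma}\label{lem:start}
There is a constant $\ell_0$, independent of $R$, such that the following holds if $R>\ell_0$. One can compute a cell $(Z,J,K)$ that is $\ell_0$ levels below the top cell, and either conclude that $J$ is mergeable or find an anchor system for it with at most $2^{2^{\ell_0}}$ anchors, each of weight $1$ and slack at most $\varepsilon$.
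\end{lemma}
\begin{proof}
Let $\Delta$ be a power of two that is large in terms of $B$, and let $s=\Delta^{100}$. Consider the cells $(Z_i,J_i,K_i)$ that are $\ell_0$ levels below the top cell. By (\ref{eq:slow}) they all have scale $K=K^*$, so $J_i$ is $K/B$-solid in $Z_i$. Any coloring therefore splits at most $B$ of the sets $J_i$.

For each $s$-tuple of these cells, number its members by the binary strings of length $\log s$. For each bit, test whether some $U\subseteq Z^*$ with $d_{Z^*}(U)\le K$ contains the sets $J_i$ with bit $1$ and avoids those with bit $0$.

Suppose that some tuple passes all its tests. Intersecting the sets $U$ and their complements gives disjoint sets $W_i\supseteq J_i$, and a set $H_1$ of at most $K\log s\le K\Delta/2$ hyperedges that contains every $\delta_{Z^*}(W_i)$. For $U\subseteq W_i$ we have $d_{Z_i}(U\cap Z_i)\le d_{W_i}(U)+|H_1\cap E(Z_i)|$. So $J_i$ is $K/(2B)$-solid in $W_i$ for all but $B\Delta$ indices of the tuple. Apply Lemma~\ref{lem:hubs} to these $W_i$ in the top cell, where $H$ consists of $H_1$ and the hyperedges of $\delta(Z^*)$ in positions at most $K\Delta/2$. Take an index $i$ that is not exceptional, and let $Z'\subseteq W_i$ be the set returned for it. A coloring that splits $J_i$ leaves at most $K/\Delta^2+K/\Delta^5+2B^2K/\Delta$ hyperedges of $\delta(Z')$ uncut. By Observation~\ref{obs:exchange} it has $d_{W_i}(Z')+\cost(Z')\le K/(2B)$, which contradicts solidity. So no coloring splits $J_i$, and $J_i$ is mergeable.

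Suppose now that no tuple passes. Then a coloring that splits $J^*$ uses fewer than $s$ colors on the monochromatic sets $J_i$. Call $i$ \emph{good} if every partition of all but at most $B$ of the other indices into fewer than $s$ classes has a class $P$ with $\rho(J_i\mid J_P)\le\varepsilon$. For a good index $i$, the sets $J_P$ with $i\notin P$ and $\rho(J_i\mid J_P)\le\varepsilon$ form the required system.

Suppose that no index is good, and fix a witnessing partition for each. Pick an index $i_1$, keep only the indices in the largest class of its partition, pick $i_2$ among them, and continue in the same way within the indices kept. If $\ell_0$ is large enough, we obtain $i_1,\dots,i_t$ with $t>2/\varepsilon$. By submodularity, $\rho(J_{i_j}\mid J_{\{i_{j+1},\dots,i_t\}})>\varepsilon$ for every $j$. Summing over $j$ contradicts $\rho\le2$.
\end{proof}

\paragraph{Lines.} Let $A$ be an anchor for $(Z,J,K)$ with slack at most $8^{-q}$, and put $\kappa=2^{-q}BK^*$. Then $r_q(J\cup A)-r_q(A)\le\kappa$. Let $N$ attain the minimum in $r_q(J\cup A)$. By Menger's theorem there are $r_q(A)$ paths from $A$ to $V\setminus Z^*$ that avoid $F_q$ and share no hyperedges. Here a path is an alternating sequence of nodes and hyperedges. We end each path at its first hyperedge in $\delta(N)$, and call the results \emph{lines}. All nodes of a line are in $N$, and all its hyperedges but the last are in $E(N)$. All but at most $\kappa$ hyperedges of $\delta(N)\setminus F_q$ are last hyperedges of lines.

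\begin{lemma}\label{lem:lines}
Consider a coloring that splits $J$ and gives all of $A$ the color $\alpha$.
\begin{enumerate}\setlength\itemsep{0pt}
\item With at most $2\kappa$ exceptions, each cut hyperedge of $E(N)$ is the first cut hyperedge of a line.
\item If $\kappa<1$, the coloring stays optimal when $N$ is recolored with $\alpha$.
\item $|\delta(N)\cap E(Z)|\le4BK+3\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a line \emph{broken} if one of its hyperedges other than the last is cut. Let $p$ be the number of broken lines, so that $\cost(N)\ge p$. All nodes of an unbroken line have color $\alpha$. So an uncut hyperedge of $\delta(N)$ with another color is of one of three kinds: it is the last hyperedge of a broken line, it lies in $F_q$, or it lies outside $F_q$ and ends no line. There are at most $\kappa$ hyperedges of each of the last two kinds. Observation~\ref{obs:exchange} gives $\cost(N)\le p+2\kappa$, which proves the first part. If $\kappa<1$, the last two kinds are absent. Recoloring $N$ then creates at most $p$ cut hyperedges and removes at least $p$, which proves the second part.

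For the third part, let $p'$ be the number of broken lines whose last hyperedge is in $E(Z)$. We have $\delta(N\cup Z)\subseteq\delta(Z)\cup(\delta(N)\setminus E(Z))$, and at most $2BK$ hyperedges of $\delta(Z)$ are uncut. Hence
\[
p\le\cost(N\cup Z)\le2BK+(p-p')+2\kappa ,
\]
so $p'\le2BK+2\kappa$. An unbroken line whose last hyperedge is in $E(Z)$ starts outside $Z$, and so uses an uncut hyperedge of $\delta(Z)$. There are at most $2BK$ such lines. Finally, at most $\kappa$ hyperedges of $\delta(N)\cap E(Z)$ end no line.
\end{proof}

The next lemma deals with strips. A coloring that splits a solid set must cut many lines near it, and the cells that these lines passed earlier mostly have the color of the anchor. So these cells can be added to the anchor.

\begin{lemma}\label{lem:step}
There is a constant $C_2$, depending only on $B$, with the following property. Let $(Z,J,K)$ have an anchor system of potential $\Phi$ in which all slacks are at most $8^{-q}$, where $2^{-q}BK^*\le K/(16B)$. Let $(Z_i,J_i,K)$, $1\le i\le m$, be disjoint proper descendants of the same scale, with $m$ constant. One can compute anchor systems for them whose potentials sum to at most $C_2\Phi$. Each new anchor has the form $A\cup J_P$ for an old anchor $A$.
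\end{lemma}
\begin{proof}
Put $y=K/B$ and $L=8B^3K$. Each $J_i$ is $y$-solid in $Z_i$. Call a hyperedge \emph{early} in $\delta(Z)$ or $\delta(Z_i)$ if its position there is at most $L$. A coloring that splits $J_i$ leaves at most $y/8$ other hyperedges uncut in each of these two lists.

We treat each anchor $A$ separately, with $N$, $\kappa\le y/16$ and the lines as above. If $|\delta(N)\cap E(Z)|>5BK$, then by Lemma~\ref{lem:lines} no coloring that splits $J$ is constant on $A$, and we discard $A$. Otherwise at most $40B^2$ indices $i$ have $d_{Z_i}(N\cap Z_i)>y/8$. Each of these inherits $A$ with its weight. From now on we consider only the other indices.

\emph{Construction.} Suppose that a line contains an early hyperedge of $\delta(Z_i)$ followed by a node of $Z_i$. The maximal subpath that starts at this node and uses only hyperedges of $E(Z_i)$ is an \emph{$i$-segment}. There are at most $L$ of them. Choose $Y_i$ with $J_i\subseteq Y_i\subseteq N\cap Z_i$ to minimize
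\[
d_{Z_i}(Y_i)+\frac y{8L}\,|\{\text{$i$-segments with a node in }Y_i\}|.
\]
Comparison with $N\cap Z_i$ gives $d_{Z_i}(Y_i)\le y/4$. A line \emph{visits} $i$ if one of its $i$-segments has a node in $Y_i$. We order the indices that a line visits by their first such segments.

Let $\mathcal L$ be the set of lines that use $\delta(Z)$ and whose first hyperedge there is early. Then $|\mathcal L|\le L$. Put $e=257B^5$. Suppose that a line of $\mathcal L$ visits $i$, and let $P$ be the set of indices preceding $i$ on it. For every $P'\subseteq P$ we give cell $i$ the anchor $A\cup J_{P'}$, with weight $\omega(A)\cdot(8/y)\cdot2^{e-|P|}$. Equal anchors are merged by adding their weights.

\emph{Monochromatic weight.} Consider a coloring that splits $J_i$ and gives $A$ the color $\alpha$. By solidity, $\cost(Y_i)>3y/4$. By Lemma~\ref{lem:lines}, more than $5y/8$ lines have their first cut hyperedge in $E(Y_i)$. Before that hyperedge, such a line enters $Z$ and $Z_i$ through uncut hyperedges. So at least $3y/8$ of these lines belong to $\mathcal L$ and have their first cut hyperedge on an $i$-segment. They visit $i$. For every $j$ that precedes $i$ on one of them, the line has a $j$-segment that is entirely of color $\alpha$ and has a node in $Y_j$.

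Suppose that $J_j$ is monochromatic in a color other than $\alpha$. Intersecting $Y_j$ with that color class increases $d_{Z_j}$ by at most $\cost(Z_j)$, and the new set avoids all segments of color $\alpha$. By the choice of $Y_j$, at most $(8L/y)\cost(Z_j)$ such segments have a node in $Y_j$. Summed over $j$, this is at most $64B^4K$. So at most $y/4$ of our lines have more than $256B^5$ such indices $j$ preceding $i$. Moreover, at most $B$ sets $J_j$ are split.

Hence on at least $y/8$ lines of $\mathcal L$, all but at most $e$ of the indices $j$ preceding $i$ have $J_j$ entirely of color $\alpha$. Each of these lines contributes monochromatic anchors of total weight at least $8\omega(A)/y$. Together they contribute at least $\omega(A)$, so we do obtain anchor systems.

\emph{Potential.} Fix a line of $\mathcal L$, and let $P$ be a uniformly random subset of the indices it visits. Let $P_{<i}$ be the part of $P$ that precedes $i$. By telescoping,
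\[
\sum_{i\in P}\rho(J_i\mid A\cup J_{P_{<i}})=\rho(J_P\mid A)\le\rho(J\mid A).
\]
The event $i\in P$ has probability $1/2$ and is independent of $P_{<i}$. So the sum of $\mathbb E\,\rho(J_i\mid A\cup J_{P_{<i}})$ over all visited $i$ is at most $2\rho(J\mid A)$. The total contribution of $A$ to the new potentials is therefore at most
\[
\bigl(40B^2+L\cdot(8/y)\cdot2^{e+1}\bigr)\,\omega(A)\rho(J\mid A).
\]
We can take $C_2=40B^2+2^{e+7}B^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irrelevant}]
Let $m\ge32C_2$ be a power of two, and let $\varphi_0=2^{2^{\ell_0}}$. Choose an integer $j_0$ with $2^{j_0/2}\ge\max(\varphi_0,16B^2)$. Put $R=10(\ell_0+j_0\log m)$ and $j_1=j_0+\lceil\log(Bk)\rceil$. By Lemma~\ref{lem:tree} we may assume that we have a tree of height at least $R\log k+\ell_0+j_1\log m=O(\log k)$. By Lemma~\ref{lem:merge} it suffices to find a cell whose set $J$ is mergeable.

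We start with the cell and the anchor system from Lemma~\ref{lem:start}, and make $j_1$ moves of $\log m$ levels each. We maintain a number $\varphi$, initially $\varphi_0$, such that the potential is at most $\varphi$ and all slacks are at most $\min(\varphi,\varepsilon)$.

Consider the $m$ cells that are $\log m$ levels below the current one. If one of them has a smaller scale, we move to it and keep the anchors. We call this move \emph{idle}. Otherwise we apply Lemma~\ref{lem:step} and move to a cell with potential at most $\varphi/32$. The anchors of slack greater than $\varphi/16$ have total weight at most $1/2$. We discard them, double the other weights, and divide $\varphi$ by $16$. This maintains the invariant. Each move multiplies the number of anchors by at most $2^m$, so their number stays polynomial.

We check the hypothesis of Lemma~\ref{lem:step} after $j$ moves, when the current scale is $K$. If $j<j_0$, then (\ref{eq:slow}) gives $K=K^*$, and $q=q_0$ works. If $j\ge j_0$, then (\ref{eq:slow}) gives $K\ge2^{-j/10}K^*$, so at most $j/10$ moves were idle. Hence all slacks are at most $\varphi_0\cdot16^{-9j/10}\le8^{-j}$, and $2^{-j}BK^*\le K/(16B)$. So $q=j$ works.

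After $j_1$ moves all slacks are at most $8^{-j_1}$, and $\kappa=2^{-j_1}BK^*<1$. Every coloring that splits the current set $J$ is constant on some anchor. By Lemma~\ref{lem:lines}, it can be changed inside $S$ to an optimal coloring that is constant on $J$. So $J$ is mergeable.
\end{proof}

\subsection{The kernels}\label{sub:kernels}

\covering*
\begin{proof}
Form a hypergraph with $S=V(G)\cup E(G)$. For each vertex $v$ there is a hyperedge $h_v$ consisting of $v$ and the edges at $v$. For $t\in T$, add to $h_t$ two new nodes outside $S$. Then $|\delta(S)|=k$. While $|E(S)|\ge k^C$, find an irrelevant hyperedge by Theorem~\ref{thm:irrelevant}, identify its nodes, and delete it. This preserves the optimum for every coloring of the nodes outside $S$. Let $Z$ be the set of vertices whose hyperedges remain.

Given $X$, assign a different color to each component of $G-X$. For $v\notin X$, give $h_v$ the color of the component of $v$. For $t\in X\cap T$, give the two outside nodes of $h_t$ different colors. Color the remaining nodes arbitrarily. At most $|X|$ hyperedges are cut. So some coloring with the same values outside $S$ cuts exactly the hyperedges of a set $X'\subseteq Z$ with $|X'|\le|X|$. This set contains $X\cap T$. If $t,t'\in T$ are connected in $G-X'$, then $h_t$ and $h_{t'}$ have the same color, so $t$ and $t'$ are connected in $G-X$.
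\end{proof}

\gfvs*
\begin{proof}
By Proposition~\ref{prop:apx}, we either reject or find a gfvs $X_0$ of size $O(k\log k)$. Untangle the labels so that all arcs of $G-X_0$ carry the identity. For $x\in X_0$, take $G-X_0$ and put back each arc between $x$ and $G-X_0$, with $x$ replaced by a new leaf. Apply Proposition~\ref{prop:gallai} to these leaves. If it gives $k+1$ paths, then $x$ is in every solution, so we delete $x$, decrease $k$ and start again. Otherwise, replacing leaves by their neighbors, we get at most $2k$ vertices of $G-X_0$ that meet all non-null paths between the leaves. Let $T$ consist of $X_0$ and all these vertices.

For each component $D$ of $G-T$ and each $t\in T$ adjacent to it, all arcs between $t$ and $D$ now have the same label $g_{D,t}$ when read from $t$. So all paths from $t$ to $t'$ through $D$ have the label $g_{D,t}g_{D,t'}^{-1}$. For each pair $t,t'\in T$, choose $k+2$ of the labels that occur in this way, and for each chosen label mark $k+1$ components that give it. In both steps we take all of them if there are fewer.

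We claim that the unmarked components can be deleted. Let $X$ be a solution of the resulting graph, with a consistent labeling $\lambda$ of what remains. Let $t,t'\notin X$ be neighbors of an unmarked component $D$. Fewer than $k+2$ labels were chosen for this pair, since otherwise $X$ would miss two marked components with different labels. So the label given by $D$ was chosen, and $X$ misses one of the $k+1$ components marked for it. Hence $\lambda(t)g_{D,t}=\lambda(t')g_{D,t'}$, and this common value extends $\lambda$ to $D$.

Only $k^{O(1)}$ components remain. For each of them, let $G_D$ be the graph on $D\cup T$ formed by the arcs that meet $D$. Apply Theorem~\ref{thm:cover} to $G_D$ and $T$, and call the result $Z_D$. Let $X$ be a solution, with a consistent labeling $\lambda$ of $G-X$. If $t$ and $t'$ are connected in $G_D-X$, then $\lambda(t)g_{D,t}=\lambda(t')g_{D,t'}$. So we may replace $X\cap V(G_D)$ by the corresponding set $X'\subseteq Z_D$ and redefine $\lambda$ on $D$. Doing this for each $D$ in turn gives a solution inside $T\cup\bigcup_DZ_D$.

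Finally, delete each set $D\setminus Z_D$. Whenever two vertices of $Z_D$ were joined by a path through $D\setminus Z_D$, join them by an arc with the label of that path. For every set $X$ of remaining vertices, the consistent labelings of the new graph minus $X$ are exactly the restrictions of those of $G-X$. So the new instance is equivalent, and it has $k^{O(1)}$ vertices and arcs.
\end{proof}

\mwc*
\begin{proof}
By Proposition~\ref{prop:apx}, we either reject or find a multiway cut $X_0$ of size at most $2k$. If $x\in X_0$ is adjacent to $k+2$ components of $G-X_0$ that contain terminals, then $x$ is in every solution. We delete it, decrease $k$ and start again. Components of $G-X_0$ with no neighbor in $X_0$ can be deleted. At most $2k(k+1)$ terminals remain.

Replace each terminal by $k+1$ copies with the same neighbors, and apply Theorem~\ref{thm:cover} to the set of all copies. If $X$ is a solution, the set $X'$ misses a copy of every terminal. So the non-terminal vertices of $X'$ form a solution inside $Z$. In the original graph, remove the non-terminal vertices outside $Z$ one at a time, each time turning the neighborhood into a clique. The result is an equivalent instance with $k^{O(1)}$ vertices.
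\end{proof}

\section{Conclusions}

The last paragraph of the proof of Theorem~\ref{thm:mwc} also gives a polynomial kernel for {\sc Vertex Multicut}, parameterized by the solution size and the number of requests together.

The exponent in Theorem~\ref{thm:cover} is an absolute constant, but our proof makes it enormous, and its true value is open. Our results concern the covering side of the duality in~\cite{LRS}; we make no claim about the Erd\H{o}s-P\'osa function itself. We also leave open whether Theorem~\ref{thm:gfvs} extends to the unbalanced cycles of a biased graph, for which the algorithms of~\cite{LW} are available but consistent labelings are not.

\end{document}
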